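# Sharp regularity and shock structure for bounded solutions of genuinely nonlinear 2×2 conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded entropy solutions of a strictly hyperbolic, genuinely nonlinear system of two conservation laws in one space dimension, with no smallness or BV assumption. We prove that they belong locally to $B^{1/3}_{3,\infty}$ and to $H^s$ for every $s<1/2$. Their jump set is rectifiable and carries all the entropy dissipation. They decay in $L^2$ like $t^{-1}$ for periodic data and like $t^{-1/4}$ for integrable data. All these exponents are optimal.

## 1. Introduction

### Setting

We consider weak solutions $u:\Omega\to\mathcal U$ of
$$\partial_tu+\partial_xf(u)=0,\qquad y=(t,x)\in\Omega\subset\mathbb R^2\ \text{open},$$
under the hypotheses of [T25, T26]. The flux $f$ is smooth near the compact set $\mathcal U\subset\mathbb R^2$, and $Df$ has real eigenvalues $\lambda_1<\lambda_2$. The Riemann invariants $(w,z)$ are smooth coordinates near $\mathcal U$ and map it onto a rectangle $I\times I'$ of arbitrary size, with $I=[w_-,w_+]$. Both fields are genuinely nonlinear:
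$$\partial_w\lambda_1>0,\qquad \partial_z\lambda_2>0 .$$

Let $\mathcal E$ be the Banach space of $C^2$ entropy pairs $P=(\eta,q)$, defined by $q_w=\lambda_1\eta_w$ and $q_z=\lambda_2\eta_z$. Put $\mu_P=\operatorname{div}_yP(u)$.

A weak solution is a **finite entropy solution** if there is a Radon measure $\nu$ on $\Omega$ such that
$$|\mu_P|\le\|P\|_{C^2}\,\nu\qquad\text{for all }P\in\mathcal E. \tag{1.1}$$
We always take the least such $\nu$. It is the supremum of the dissipation measures, as in [T25]. The **jump set** is
$$J=\Big\{y\in\Omega:\ \limsup_{r\to0}\nu(B_r(y))/r>0\Big\}.$$

A weak solution is an **entropy solution** if $\mu_P\le0$ whenever $\eta$ is convex, that is, lies above its tangent planes on $\mathcal U$. When speaking of entropy solutions we assume that some entropy $E$ extends to a uniformly convex $C^2$ function on the convex hull of $\mathcal U$. Entropy solutions then satisfy (1.1), by Lemma 2.2. Vanishing viscosity limits with values in $\mathcal U$ are entropy solutions.

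Constants $c,C>0$ depend only on the system, $\mathcal U$ and $E$.

### Previous results

*Regularity.* Compensated compactness [DiP] gives strong compactness, but no modulus of continuity. For uniformly convex scalar laws, Golse and Perthame [GP] proved that finite entropy solutions lie in $B^{1/3}_{3,\infty}$, which is optimal by [DW]. For systems, fractional regularity was known under special structure, notably for gas dynamics with $\gamma=3$ [LPT, AMT26]. For other polytropic gases away from vacuum, Golse [G] obtained a logarithmic modulus. Glimm and Lax [GL] constructed $BV_{\rm loc}$ solutions from small bounded data. The available uniqueness theorems [BMV, CFK] do not identify an arbitrary bounded entropy solution with one of these. To my knowledge, no positive order of differentiability was known for general systems.

*Structure.* For scalar laws, rectifiability of $J$ and concentration of the dissipation on it were studied in [DOW, DR, BM, M]. The case $\gamma=3$ is treated in [AMT26]. For general systems, Ancona, Marconi and Talamini [AMT25] proved that $u$ has vanishing mean oscillation outside $J$. Talamini proved strong continuity in time [T25] and the existence of strong traces on Lipschitz curves [T26]. Rectifiability and concentration are conjectured in [AMT25], and rectifiability is listed as open in [T25].

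*Decay.* Sharp rates are known for the Glimm–Lax solutions. For large data, Chen and Frid [CF1] proved decay of periodic solutions without a rate. In [T25] a space-time $L^4$ bound is proved for vanishing viscosity solutions with integrable data.

### Results

**Theorem A (regularity).** *Let $B_{4r}\subset\Omega$ and $h\in\mathbb R^2$ with $0<|h|\le r$.*

*(i) Every finite entropy solution satisfies*
$$\int_{B_r}|u(y+h)-u(y)|^3dy\le C|h|\,\big(r+\nu(B_{3r})\big).$$
*For entropy solutions the right side is at most $Cr|h|$.*

*(ii) Every entropy solution satisfies, for $2<p\le3$,*
$$\int_{B_r}|u(y+h)-u(y)|^pdy\le C_p\,r|h|\,\log^p(2r/|h|).$$
*Consequently $u\in W^{s,p}_{\rm loc}(\Omega)$ for all $2\le p<\infty$ and $s<1/p$.*

A single shock saturates (i) and does not belong to $W^{1/p,p}_{\rm loc}$, so the exponents are optimal.

**Theorem B (structure).** *For every finite entropy solution, $J$ is countably $\mathcal H^1$-rectifiable and $\nu(\Omega\setminus J)=0$.*

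**Corollary C.** *Let $u$ be a finite entropy solution.*

*(i) At $\mathcal H^1$-a.e. point of $J$, with unit normal $n$, $u$ has distinct strong one-sided traces $u^\pm$. For every $P\in\mathcal E$,*
$$\mu_P=\big(P(u^+)-P(u^-)\big)\cdot n\ \mathcal H^1\llcorner J .$$

*(ii) If $B_{2r}\subset\Omega$ and $\mathcal H^1(J\cap B_{2r})=0$, then $|\nabla u|\le C/r$ in $B_r$. In particular, every continuous finite entropy solution is locally Lipschitz.*

Without an entropy condition, continuous weak solutions can be wild [CVY].

**Theorem D (decay).** *Let $u$ be an entropy solution on $(0,\infty)\times\mathbb R$. The following hold for a.e. $t>0$.*

*(i) If $u$ has period $\ell$ in $x$ and mean $\bar u$, then*
$$\Big(\frac1\ell\int_0^\ell|u(t,x)-\bar u|^2dx\Big)^{1/2}\le\frac{C\ell}{t}.$$

*(ii) If $u(t)\to u_0$ in $L^1_{\rm loc}$ as $t\to0$, and $m=\|u_0-\bar u\|_{L^1}<\infty$ for some $\bar u\in\mathcal U$, then*
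$$\|u(t)-\bar u\|_{L^1}\le Cm,\qquad \|u(t)-\bar u\|_{L^2}\le C\,m^{3/4}\,t^{-1/4}.$$

Sawtooth waves and $N$-waves of two uncoupled Burgers equations attain these rates.

The results apply to isentropic gas dynamics with any $\gamma\ge1$, for solutions that take values in a compact convex set away from vacuum and dissipate the entropies convex on that set. To enclose this set in a rectangle, modify the pressure outside the range of the density, preserving genuine nonlinearity, so that it is linear near $0$ and $\infty$.

We do not treat vacuum, and we do not prove uniqueness, BV bounds or decay in $L^\infty$.

### Method

There are three new ingredients.

1. The kinetic entropies of Perthame and Tzavaras [PT] are known to be positive, with monotone speed, only near their level $w=\xi$. We construct a family that has both properties everywhere (§2).
2. The kinetic speed depends on $u$, so speeds at different points cannot be compared. We use an interaction functional, in the spirit of [GP, T25], in which distance is measured by the *mass of an entropy* between the two points. Speeds are then compared only at the same point (§3).
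3. We prove two rectifiability criteria for planar vector fields with disjoint supports (§5). The first adapts Marconi's envelope argument [M] and the use of Smirnov's theorem in [AMT26]. The second bounds the length of a polygon through randomly sampled dissipation points.

Everything proved for $w$ holds for $z$ with the same proof.

## 2. A positive family of entropies with monotone speed

Write $A\wedge B=A^0B^1-A^1B^0$ for vectors in $\mathbb R^2$.

**Proposition 2.1.** *There are entropy pairs $V_\xi=(\Theta_\xi,\Xi_\xi)$, $\xi\in I$, smooth in $(\xi,w,z)$, such that on all of $I\times\mathcal U$, with $v_\xi=\Xi_\xi/\Theta_\xi$,*
$$0<c_0\le\Theta_\xi\le C_0,\qquad \partial_\xi v_\xi\ge c,\qquad v_\xi=\lambda_1\ \text{ on }\{w=\xi\}. \tag{2.1}$$

*Proof.* We start from the family of [PT]; see also [T25, §2]. Let $g>0$ solve $(\lambda_2-\lambda_1)g_z=(\partial_z\lambda_1)g$, with $g=1$ on the bottom side of the rectangle. Let $\Theta^0_\xi$ solve the linear Goursat problem
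$$(\lambda_1\eta_w)_z=(\lambda_2\eta_z)_w,\qquad \eta=1\text{ on the bottom side},\qquad \eta=g\text{ on }\{w=\xi\}.$$
It is smooth in $(\xi,w,z)$. If $\Xi^0_\xi$ is its flux, then $\Xi^0_\xi-\lambda_1\Theta^0_\xi$ is constant on $\{w=\xi\}$, by the equation for $g$. Normalize this constant to zero and put $V^0_\xi=(\Theta^0_\xi,\Xi^0_\xi)$.

For a large parameter $\kappa$, set $N(d)=d\cosh\kappa d$ and
$$V_\xi(w,z)=V^0_\xi(w,z)+\int_\xi^wN''(s-\xi)\,V^0_s(w,z)\,ds .$$
This is an entropy pair, because differentiating the upper limit produces a multiple of $(1,\lambda_1)$. It equals $V^0_\xi$ on $\{w=\xi\}$, which gives the last property in (2.1).

Fix $(w,z)$ and put $W(s)=V^0_s(w,z)$, $A=W(w)$, $B=W'(w)$. The function $\Xi^0_\xi-\lambda_1\Theta^0_\xi$ vanishes for $\xi=w$, and its $w$-derivative is $-(\partial_w\lambda_1)\Theta^0_\xi$. Its $\xi$-derivative at $\xi=w$ is therefore $g\,\partial_w\lambda_1$. Hence
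$$A^0=g\ge c,\qquad A\wedge B=g^2\,\partial_w\lambda_1\ge c .$$
With $d=w-\xi$, two integrations by parts give $V_\xi=Y(d)+R(d)$, where
$$Y=N'A-NB,\qquad R(d)=\int_0^dN(d-s)\,W''(w-s)\,ds .$$

Suppose $d\ge0$. In the following estimates the constants do not depend on $\kappa\ge1$. Let $\mathsf L=\partial_d-\kappa$. Then
$$\mathsf LN=\cosh\kappa d-\kappa d\,e^{-\kappa d}\in(0,e^{\kappa d}],\qquad N-d\,\mathsf LN=\kappa d^2e^{-\kappa d}. \tag{2.2}$$
In particular $N\le N'/\kappa$. Since $|R|\le CN$, we get $\Theta_\xi=N'(d)\,(g+O(1/\kappa))$, which is positive for large $\kappa$.

The formulas (2.2) and their derivatives give
$$|\mathsf LY|\le C\kappa e^{\kappa d},\qquad |Y-d\,\mathsf LY|\le Ce^{\kappa d}.$$
Since $N(0)=0$, we have $\mathsf LR=\int_0^d(\mathsf LN)(d-s)W''(w-s)\,ds$. Thus $|\mathsf LR|\le C\kappa^{-1}e^{\kappa d}$ and
$$|R-d\,\mathsf LR|\le C\int_0^d\Big(\kappa(d-s)^2e^{-\kappa(d-s)}+s\,e^{\kappa(d-s)}\Big)ds\le C\kappa^{-2}e^{\kappa d}.$$
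Every vector function $X(d)$ satisfies $X\wedge X'=(X-d\,\mathsf LX)\wedge\mathsf LX$. Applying this to $Y+R$ and to $Y$, and using $\partial_\xi=-\partial_d$, we obtain
$$V_\xi\wedge\partial_\xi V_\xi=-Y\wedge Y'+O(\kappa^{-1}e^{2\kappa d})=(N'^2-NN'')\,A\wedge B+O(\kappa^{-1}e^{2\kappa d}).$$
Finally,
$$N'^2-NN''=\cosh^2\kappa d-\kappa^2d^2\ge\tfrac12\cosh^2\kappa d .$$
So $\Theta_\xi^2\,\partial_\xi v_\xi=V_\xi\wedge\partial_\xi V_\xi>0$ for large $\kappa$.

Since $N$ is odd, the case $d\le0$ is the same computation in the variable $|d|$. There $B$ is replaced by $-B$, $W''(w-s)$ by $W''(w+s)$, and $\partial_\xi=\partial_{|d|}$. Fix $\kappa$ large. Compactness gives the uniform bounds in (2.1). ∎

For $\rho\in L^\infty(I)$ define
$$P^+_\rho=\int_{w_-}^w\rho(\xi)V_\xi\,d\xi,\qquad P^-_\rho=\int_w^{w_+}\rho(\xi)V_\xi\,d\xi .$$
If $\rho\in C^1$, these pairs belong to $\mathcal E$, by the last property in (2.1). So for finite entropy solutions
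$$|\mu_{P^\pm_\rho}|\le C\big(\|\rho\|_\infty+\|\rho'\|_\infty\big)\nu . \tag{2.3}$$
By approximation, (2.3) holds for Lipschitz $\rho$.

**Lemma 2.2.** *An entropy solution is a finite entropy solution, and $c|\mu_E|\le\nu\le C|\mu_E|$, where $\mu_E\le0$ is the dissipation of $E$. If $B_{4r}\subset\Omega$, then $\nu(B_{3r})\le Cr$. Moreover, for bounded $\rho$,*
$$\pm\rho'\ge-K\ \text{ in distributions},\ K\ge0\quad\Longrightarrow\quad\mu_{P^\pm_\rho}\le C\big(\|\rho\|_\infty+K\big)\nu . \tag{2.4}$$

*Proof.* Suppose that $|\nabla\eta|\le K$ and $\nabla^2\eta\ge-K$ in the coordinates $(w,z)$. Taylor's formula on the rectangle and the smoothness of the coordinates give, in the conserved variables,
$$\eta(u')\ge\eta(u)+D\eta(u)(u'-u)-CK|u'-u|^2 .$$
Hence $\eta+CKE$ is convex, and $\mu_P\le CK|\mu_E|$. Applying this to $\pm P$ proves the first claim. Testing $\mu_E\le0$ with a cutoff proves the second.

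For smooth $\rho$, the entropy of $P^\pm_\rho$ satisfies $\eta_{ww}=\pm\rho'(w)g+O(\|\rho\|_\infty)$. All its other derivatives of order at most two are $O(\|\rho\|_\infty)$. This gives (2.4), and the general case follows by mollifying $\rho$. ∎

## 3. The interaction estimate

Write $D_hw(t,x)=w(t,x+h)-w(t,x)$.

**Proposition 3.1.** *Let $\Lambda=2C_0/c_0$, $h>0$ and $\zeta\in C^1_c(\Omega;[0,1])$. Suppose that $\zeta=1$ on $A+\{0\}\times[0,h]$ for a Borel set $A$, and that*
$$S:=\operatorname{supp}\zeta+\{0\}\times[-\Lambda h,\Lambda h]\subset\Omega .$$
*Every finite entropy solution satisfies*
$$\int_A|D_hw|^3dy\le Ch\,\nu(S)+C\int_{|s|<\Lambda h}\int|\nabla\zeta|\,|D_sw|^2\,dy\,ds. \tag{3.1}$$
*Every entropy solution satisfies, for $2<p\le3$,*
$$\int_A(D_hw)_+^p\,dy\le C_p\,h\,\big(\nu(S)+\|\nabla\zeta\|_{L^1}\big). \tag{3.2}$$

*Proof.* **Step 1: an identity.** A superscript $\varepsilon$ denotes convolution in $y$ with a nonnegative mollifier. Near $S$ define
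$$(\theta_\xi,j_\xi)=(V_\xi(u))^\varepsilon,\qquad(\chi^\pm_\xi,\psi^\pm_\xi)=\big(V_\xi(u)\mathbf 1_{\{\pm(w-\xi)>0\}}\big)^\varepsilon ,$$
and let $r_\xi$ and $r^\pm_\xi$ be the divergences of these fields. Then $c_0\le\theta_\xi\le C_0$ and $|r_\xi|\le C\nu^\varepsilon$. For every $y$ and every bounded $\rho$,
$$\int_I\rho(\xi)\,r^\pm_\xi(y)\,d\xi=(\mu_{P^\pm_\rho})^\varepsilon(y). \tag{3.3}$$
Thus (2.3) and (2.4) can be used pointwise, with $\rho$ depending on $y$.

Choose a smooth nonincreasing $\varphi\ge0$ on $[0,\infty)$, with $\varphi'=-1$ on $[0,C_0]$ and $\varphi=0$ on $[2C_0,\infty)$. Fix $\sigma\in\{1,-1\}$. For $(t,x)\in\operatorname{supp}\zeta$, $0\le\sigma(x'-x)\le\Lambda h$ and $a\in I$, put
$$K_a(t,x,x')=\varphi\Big(\frac\sigma h\int_x^{x'}\theta_a(t,x'')\,dx''\Big).$$
This kernel vanishes when $|x'-x|=\Lambda h$, and
$$0\le K_a\le C,\qquad|\partial_aK_a|\le C. \tag{3.4}$$

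Let $a<b$. Below, quantities marked $+$ are taken at level $b$ and at the point $(t,x)$. Quantities marked $-$ are taken at level $a$ and at the point $(t,x')$. The function $\varphi'$ has the same argument as $\varphi$ in $K_a$. Direct differentiation gives
$$\partial_t(\chi^+\chi^-K_a)+\partial_x(\psi^+\chi^-K_a)+\partial_{x'}(\chi^+\psi^-K_a)=\sigma\mathcal D+\mathcal S, \tag{3.5}$$
where
$$\mathcal D=\frac{|\varphi'|}h\Big[\chi^-\big(\psi^+\theta_a(x)-\chi^+j_a(x)\big)-\chi^+\big(\psi^-\theta_a(x')-\chi^-j_a(x')\big)\Big],$$
$$\mathcal S=r^+\chi^-K_a+\chi^+r^-K_a+\frac{\sigma\varphi'}h\,\chi^+\chi^-\int_x^{x'}r_a\,dx'' .$$

Let $\langle\,\cdot\,\rangle$ denote integration against $\zeta(t,x)(b-a)^{p-3}$ over $t$, $x$, $0<\sigma(x'-x)<\Lambda h$ and $a<b$ in $I$. The weight is integrable because $p>2$. Write $u'=u(t,x')$ and $w'=w(t,x')$. The limits in Steps 2 and 3 follow by dominated convergence.

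**Step 2: the left side.** Integrate by parts. The boundary term on $x=x'$ is a multiple of $\psi^+\chi^--\chi^+\psi^-$. It tends to zero as $\varepsilon\to0$, since $\{w>b\}$ and $\{w<a\}$ are disjoint. The remaining terms contain $\nabla\zeta$, and in the limit they are supported in $\{w'<a<b<w\}$. Therefore
$$\limsup_{\varepsilon\to0}|\langle\sigma\mathcal D+\mathcal S\rangle|\le C_p\int_{|s|<\Lambda h}\int|\nabla\zeta|\,|D_sw|^{p-1}dy\,ds=:\mathcal R. \tag{3.6}$$

**Step 3: the main term.** The second term in $\mathcal D$ tends to zero, because both fields in it become multiples of $V_a(u')$. The first term in the bracket tends to
$$\Theta_a(u')\,(V_a\wedge V_b)(u)\,\mathbf 1_{\{w'<a\}}\mathbf 1_{\{w>b\}} .$$
By (2.1), $V_a\wedge V_b\ge c(b-a)$ everywhere. Also $|\varphi'|=1$ when $|x'-x|\le h$. Integrating in $a$ and $b$ gives
$$\lim_{\varepsilon\to0}\langle\mathcal D\rangle\ge\frac ch\int_0^h\!\!\int\zeta\,\big(w(t,x)-w(t,x+\sigma s)\big)_+^p\,dy\,ds. \tag{3.7}$$

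**Step 4: the sources.** By Fubini's theorem, the third term of $\mathcal S$ contributes at most $C_ph\int_S\nu^\varepsilon$ in absolute value.

In the first term, fix $(t,x)$. Apart from the factor $\zeta(t,x)$, the function $r^+_b$ is integrated against
$$\rho(b)=\int_0^{|I|}\delta^{p-3}G(b-\delta)\,d\delta,\qquad G(a)=\int\chi^-_aK_a\,dx',$$
where $G=0$ for $a<w_-$. In the second term, fix $(t,x')\in S$. Then $r^-_a$ is integrated against
$$\tilde\rho(a)=\int\zeta\,K_a\int_0^{|I|}\delta^{p-3}\chi^+_{a+\delta}\,d\delta\,dx,$$
where $\chi^+_b=0$ for $b>w_+$. The space integrals run over intervals of length $\Lambda h$, so $|\rho|,|\tilde\rho|\le C_ph$.

If $p=3$, then $\rho(b)=\int_{w_-}^bG$, and the inner integral in $\tilde\rho$ is $\int_a^{w_+}\chi^+_b\,db$. By (3.4), both functions have Lipschitz constant at most $Ch$. So (2.3) and (3.3) give
$$|\langle\mathcal S\rangle|\le Ch\int_S\nu^\varepsilon\qquad(p=3).$$

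For general $p$, the positivity and smoothness of $\Theta$ give $\partial_a\chi^-_a\ge-C$ and $\partial_b\chi^+_b\le C$ in distributions. These bounds persist after the extensions by zero. With (3.4) they yield $\rho'\ge-C_ph$ and $\tilde\rho'\le C_ph$. For entropy solutions, (2.4) and (3.3) then give the one-sided bound
$$\langle\mathcal S\rangle\le C_ph\int_S\nu^\varepsilon .$$

**Step 5: conclusion.** Since $S$ is compact, $\limsup\int_S\nu^\varepsilon\le\nu(S)$. By (3.6) and (3.7),
$$\frac1h\int_0^h\!\!\int\zeta\,\big(w(t,x)-w(t,x+\sigma s)\big)_+^p\,dy\,ds\le C_ph\,\nu(S)+C\mathcal R .$$
This holds for $p=3$ and both signs of $\sigma$. For entropy solutions it also holds for $2<p\le3$ and $\sigma=-1$, where only the upper bound on $\langle\mathcal S\rangle$ is needed.

The choice $\sigma=1$ controls negative increments, and $\sigma=-1$ controls positive increments. Finally,
$$(D_hw)_\pm(t,x)\le(D_sw)_\pm(t,x)+(D_{h-s}w)_\pm(t,x+s).$$
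Raise this to the power $p$, integrate over $A$, and average over $0<s<h$. This gives (3.1) and (3.2). ∎

## 4. Regularity and decay

### Proof of Theorem A

By scaling, take $r=1$. Since $u$ is bounded, it suffices to consider small increments. Choose $\zeta=1$ on $B_2$ with support in $B_{5/2}$. Then (3.1), applied to $w$ and $z$, gives
$$\|D_hu\|^3_{L^3(B_{7/4})}\le Ch\,(1+\nu(B_3)).$$

Now let $u$ be an entropy solution. Put $\tilde w=\zeta_1w$, where $\zeta_1\ge0$ is smooth, equals $1$ on $B_{3/2}$ and is supported in $B_{7/4}$. By (3.2) and Lemma 2.2,
$$\|(D_h\tilde w)_+\|_{L^p(\mathbb R^2)}\le C_ph^{1/p}\qquad\text{for all }h>0.$$
The identity $D_{2h}\tilde w(x)=D_h\tilde w(x)+D_h\tilde w(x+h)$ implies
$$(D_h\tilde w)_-(x)+(D_h\tilde w)_-(x+h)\le(D_{2h}\tilde w)_-(x)+(D_h\tilde w)_+(x)+(D_h\tilde w)_+(x+h).$$
The $L^p$ norm of the left side is at least $2^{1/p}\|(D_h\tilde w)_-\|_p$. Hence $n(h)=h^{-1/p}\|(D_h\tilde w)_-\|_p$ satisfies
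$$n(h)\le n(2h)+C_p .$$
Since $n\le C$ on $[1,2]$, we get $n(h)\le C_p\log(2/h)$. The same holds for $z$, so
$$\|D_hu\|_{L^p(B_{5/4})}\le C_ph^{1/p}\log(2/h).$$

Time increments follow from the equation. Let $u^h$ be the mollification of $u$ in $x$ at scale $h$. Then $\partial_tu^h=-\partial_x(f(u))^h$, so
$$\|u-u^h\|_{L^p(B_{9/8})}+h\|\partial_tu^h\|_{L^p(B_{9/8})}\le C\sup_{0<s\le h}\|D_su\|_{L^p(B_{5/4})}.$$
Thus time increments obey the same bounds as space increments.

This proves both inequalities. The Sobolev statement follows directly for $2<p\le3$, by Hölder's inequality for $p=2$, and from the boundedness of $u$ for $p>3$. ∎

### Proof of Theorem D

In case (i), rescale so that $\ell=1$ and let $X=\mathbb R/\mathbb Z$. In case (ii) let $X=\mathbb R$. Put
$$e(t)=\int_X\big(E(u)-E(\bar u)-DE(\bar u)(u-\bar u)\big)dx .$$
This is comparable to $\|u(t)-\bar u\|^2_{L^2(X)}$.

Integrate the entropy inequality over $X$. In case (ii), integrate over expanding trapezoids, using that the relative entropy flux is $O(|u-\bar u|^2)$. After modification on a null set, $e$ is nonincreasing and right-continuous, and $\nu((s,\infty)\times X)\le Ce(s)$. In case (ii) we also have $e\le Cm$.

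In case (ii), apply (2.4) to $P^+_\rho$ with $\rho=\mathbf 1_{\{\xi>w(\bar u)\}}$. Its entropy is comparable to $(w-w(\bar u))_+$, and $|q|\le C\eta$. Integration over trapezoids gives
$$\int(w(t,x)-w(\bar u))_+\,dx\le Cm+C\nu((0,\infty)\times\mathbb R)\le Cm .$$
The negative part is handled with $P^-$, and $z$ in the same way. This proves the $L^1$ bound.

Now use (3.1) with $\zeta=\zeta_0(t)\zeta_1(x/R)$, where $\zeta_0$ is compactly supported in $(s,\infty)$ and $\int|\zeta_0'|\le2$. Let $R\to\infty$, after dividing by $R$ in the periodic case. Then let $\zeta_0$ increase to $\mathbf 1_{(s,\infty)}$. We obtain
$$\int_s^\infty\|D_hu(t)\|^3_{L^3(X)}dt\le Ch\,e(s)\qquad\text{for all }h>0. \tag{4.1}$$
By Jensen's inequality, the same bound holds for $u-u_h$, where $u_h(t,x)=\frac1h\int_0^hu(t,x+s')\,ds'$.

We turn this space-time bound into decay, much as in [SS]. For $\alpha>0$, let $T_\alpha$ be the length of the time interval on which $\alpha<e\le2\alpha$.

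*Case (i).* Take $h=1$, so that $u_h=\bar u$. On this interval $\|u-\bar u\|_3^3\ge c\alpha^{3/2}$. So (4.1) gives $T_\alpha\le C\alpha^{-1/2}$.

*Case (ii).* We have $\|u_h-\bar u\|_2^2\le Cm^2/h$. Choose $h=C'm^2/\alpha$ with $C'$ large. Then $\|u-u_h\|_2^2\ge c\alpha$ on the interval, and
$$\|u-u_h\|_3^3\ge\frac{\|u-u_h\|_2^4}{\|u-u_h\|_1}\ge\frac{c\alpha^2}m .$$
So (4.1) gives $T_\alpha\le Cm^3\alpha^{-2}$.

If $e(t)>0$, sum these bounds over $\alpha=2^je(t)$, $j\ge-1$. This gives $t\le Ce(t)^{-1/2}$ in case (i) and $t\le Cm^3e(t)^{-2}$ in case (ii). ∎

## 5. Flows with disjoint supports

Fix a Borel representative of a finite entropy solution $u$, a closed ball $\mathbb B\subset\Omega$, and $L=1+\max|v_\xi|$. We call a measure *rectifiable* if it is concentrated on countably many Lipschitz curves.

A *flow* is a bounded Borel field $F=(F^0,F^1)$ on $\mathbb R^2$, vanishing outside $\mathbb B$, such that $|F^1|\le LF^0$ and $\operatorname{div}F$ is a finite measure. Two flows $F,\tilde F$ are *disjoint* if $F^0\tilde F^0=0$ everywhere.

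We use Smirnov's theorem [S, Theorem C]; see also [PS]. Let $F$ be a finite vector measure whose divergence is a finite measure, and suppose that no nonzero field $\lambda F$ with $0\le\lambda\le1$ is divergence-free. Then $F$ is a superposition of oriented rectifiable arcs, with no cancellation in either $F$ or $\operatorname{div}F$.

A flow satisfies this hypothesis, since testing $\operatorname{div}(\lambda F)=0$ with the function $t$ gives $\int\lambda F^0=0$. The arcs are tangent to $F$, so they are graphs over time. We obtain a finite measure $\omega$ on $L$-Lipschitz functions $\gamma$, each defined on a nondegenerate compact interval and with graph in $\mathbb B$, with these properties:

- **(S1)** For a.e. $t$, the image under $\gamma\mapsto\gamma(t)$ of $\omega$, restricted to the curves defined at $t$, is $F^0(t,x)\,dx$.
- **(S2)** For $\omega$-a.e. $\gamma$ and a.e. $t$ in its domain, $F^0>0$ and $\dot\gamma=F^1/F^0$ at $(t,\gamma(t))$.
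- **(S3)** The initial points are distributed as $(\operatorname{div}F)_+$ and the final points as $(\operatorname{div}F)_-$.

We write $\tilde\omega$ for the measure associated with $\tilde F$.

Suppose that a measure $\lambda$ is dominated by an endpoint distribution of $\omega$ and by an endpoint distribution of $\tilde\omega$. Disintegrate with respect to these endpoints and define the *coupling*
$$\Pi=\int\omega_y\otimes\tilde\omega_y\,d\lambda(y).$$
Its marginals are at most $\omega$ and $\tilde\omega$. It is carried by pairs that share the relevant endpoint, and this point has distribution $\lambda$.

**Lemma 5.1.** *Let $F,\tilde F$ be disjoint flows. For $\omega\otimes\tilde\omega$-a.e. pair of curves whose domains overlap in a nondegenerate interval, the two graphs are disjoint.*

*Proof.* By (S1) and the continuity of translations in $L^1$,
$$\iint\big|\{t:|\gamma(t)-\tilde\gamma(t)|<\delta\}\big|\,d\omega\,d\tilde\omega=\int_{|s|<\delta}\int F^0(t,x)\tilde F^0(t,x+s)\,dy\,ds=o(\delta).$$
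If such a pair meets, the integrand on the left is at least $\delta/2L$ for all small $\delta$. Divide by $\delta$ and apply Fatou's lemma. ∎

**Lemma 5.2 (equal signs).** *If $F,\tilde F$ are disjoint flows, then the measures $\min\{(\operatorname{div}F)_-,(\operatorname{div}\tilde F)_-\}$ and $\min\{(\operatorname{div}F)_+,(\operatorname{div}\tilde F)_+\}$ are rectifiable.*

*Proof.* By time reversal it suffices to treat the first measure. Let $\Pi$ be its coupling, carried by pairs with the same final point.

By (S2) and disjointness, the two curves of $\Pi$-a.e. pair do not coincide on their common domain. So some rational point $(t_0,x_0)$ lies strictly between them, with $t_0$ interior to both domains. Fix such a point and, by symmetry, the order $\gamma(t_0)<x_0<\tilde\gamma(t_0)$.

Among curves with $t_0$ interior to their domain, let $\mathcal A$ consist of those with $\gamma(t_0)<x_0$, and $\tilde{\mathcal A}$ of those with $\tilde\gamma(t_0)>x_0$. We may assume $\omega(\mathcal A)>0$ and $\tilde\omega(\tilde{\mathcal A})>0$. Extend the curves past their final times, with slope $-L$ in $\mathcal A$ and slope $L$ in $\tilde{\mathcal A}$.

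By Lemma 5.1, $\gamma\le\tilde\gamma$ on $[t_0,\infty)$ for $\omega\otimes\tilde\omega$-a.e. pair in $\mathcal A\times\tilde{\mathcal A}$. The function
$$\Gamma(t)=\omega\text{-}\operatorname*{ess\,sup}_{\gamma\in\mathcal A}\gamma(t)$$
is $L$-Lipschitz. Checking at rational times, we find $\gamma\le\Gamma\le\tilde\gamma$ on $[t_0,\infty)$ for $\omega$-a.e. $\gamma\in\mathcal A$ and $\tilde\omega$-a.e. $\tilde\gamma\in\tilde{\mathcal A}$.

Each of these inequalities involves only one curve, so they also hold for $\Pi$-a.e. pair in $\mathcal A\times\tilde{\mathcal A}$. The common final point of such a pair lies on the graph of $\Gamma$. There are countably many such graphs. ∎

For opposite signs we need a balance law between curves. Call a Lipschitz function $X$ with graph in $\mathbb B$ *good* if, for a.e. $t$, $X(t)$ is a Lebesgue point of $u(t,\cdot)$ with Lebesgue value $u(t,X(t))$. By (S1), almost every curve of a flow is good. Put
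$$\Phi^\xi_X(t)=\Theta_\xi(u)\big(v_\xi(u)-\dot X(t)\big),\qquad u=u(t,X(t)).$$

Let $X\le X'$ be good on $[t_0,t_1]$. Then $m^\xi(t)=\int_{X(t)}^{X'(t)}\Theta_\xi(u)\,dx$ has a representative that satisfies $c_0(X'-X)\le m^\xi\le C_0(X'-X)$ everywhere and, for $t_0\le s\le s'\le t_1$,
$$\Big|m^\xi(s')-m^\xi(s)-\int_s^{s'}(\Phi^\xi_X-\Phi^\xi_{X'})\,dt\Big|\le C\,\nu\big(\{t_0<t<t_1,\ X(t)<x\le X'(t)\}\big). \tag{5.1}$$
To see this, test $\operatorname{div}V_\xi(u)$ with $\phi(t)\,[H_\delta(x-X(t))-H_\delta(x-X'(t))]$, where $H_\delta(s)=\min\{1,s_+/\delta\}$, and let $\delta\to0$. The Lebesgue point property identifies the boundary fluxes. It follows that $(m^\xi)'-\Phi^\xi_X+\Phi^\xi_{X'}$ is the time projection of $\mu_{V_\xi}$ restricted to the strip. Take the right-continuous representative of $m^\xi$, with the left limit at $t_1$.

**Lemma 5.3 (opposite signs).** *There is $\epsilon_0>0$, depending only on the system, with the following property. Let $a\ne b$ in $I$ and $\epsilon=\epsilon_0|b-a|$. Let $F,\tilde F$ be disjoint flows such that, wherever the quotients are defined,*
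$$|F^1/F^0-v_b(u)|\le\epsilon,\qquad|\tilde F^1/\tilde F^0-v_a(u)|\le\epsilon .$$
*Then $\min\{(\operatorname{div}F)_+,(\operatorname{div}\tilde F)_-\}$ is rectifiable.*

*Proof.* **Step 1: sampling.** The coupling $\Pi$ is carried by pairs in which $\tilde\gamma$ ends where $\gamma$ starts. Concatenate each pair into one curve $\Gamma$, and *mark* the junction $(\tau,\Gamma(\tau))$.

By a countable decomposition, we may restrict $\Pi$ to the curves that are defined on a fixed interval $[t_0,t_1]$ and satisfy $t_0<\tau<t_1$. Normalize this restriction and draw independent samples $(\Gamma_j,\tau_j)$, $j\ge1$. Almost surely the following hold.

- The marked points are dense in the support of their distribution.
- Each $\Gamma_j$ is good. Almost everywhere, its speed is within $\epsilon$ of $v_a(u)$ before $\tau_j$ and within $\epsilon$ of $v_b(u)$ after $\tau_j$.
- If $\tau_i<\tau_j$, then $\Gamma_i(t)\ne\Gamma_j(t)$ for all $t\in[\tau_i,\tau_j]$.

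The last property follows from Lemma 5.1, since for $i\ne j$ the law of $(\gamma_i,\tilde\gamma_j)$ is absolutely continuous with respect to $\omega\otimes\tilde\omega$.

Fix such a sample. We show that the first $N$ marked points lie on a polygonal path whose length is bounded independently of $N$. By the Arzelà–Ascoli theorem, one Lipschitz curve then contains all marked points, and hence their closure. This will prove the lemma.

**Step 2: ordering.** Let $X_1(t)\le\dots\le X_N(t)$ be the increasing rearrangement of $\Gamma_1(t),\dots,\Gamma_N(t)$. Each $X_i$ is $L$-Lipschitz and good, and $\dot X_i=\dot\Gamma_j$ a.e. on $\{X_i=\Gamma_j\}$.

Call $\Gamma_j$ *early* before $\tau_j$ and *late* after $\tau_j$. By the third property, an early curve never meets a late one, and every curve through a marked point is itself marked there. So $X_i$ has a well-defined, locally constant type away from marked points. Whenever it passes through a marked point, it changes from early to late.

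Each $X_i$ is early at $t_0$ and late at $t_1$, so it passes through exactly one marked point. Relabel this point $y_i=(\tau_i,X_i(\tau_i))$. Each of the first $N$ marked points occurs among the $y_i$. Writing $\Phi_i^\xi=\Phi^\xi_{X_i}$, we have almost everywhere
$$\begin{aligned}&|\Phi^a_i|\le C\epsilon&&\text{for }t<\tau_i,\\&|\Phi^b_i|\le C\epsilon,\qquad\operatorname{sgn}(a-b)\,\Phi^a_i\ge c|b-a|-C\epsilon&&\text{for }t>\tau_i.\end{aligned} \tag{5.2}$$

**Step 3: length.** For $1\le i<N$ put
$$d_i=X_{i+1}-X_i,\qquad s_i=\min\{\tau_i,\tau_{i+1}\},\qquad s_i'=\max\{\tau_i,\tau_{i+1}\},$$
and let $\Delta=\sum_i(s_i'-s_i)$. Let $C_{\mathbb B}$ denote constants bounded by $C(\operatorname{diam}\mathbb B+\nu(\mathbb B))$. The strips $\{X_i<x\le X_{i+1}\}$ are disjoint, so their errors in (5.1) sum to at most $C_{\mathbb B}$.

Apply (5.1) with $\xi=a$ to the $i$-th strip on $[t_0,s_i]$, and sum over $i$. The fluxes through the interior curves cancel except between the times $s_{i-1}$ and $s_i$:
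$$c_0\sum_id_i(s_i)\le C_{\mathbb B}+\sum_{i=2}^{N-1}\Big|\int_{s_{i-1}}^{s_i}\Phi^a_i\,dt\Big| .$$
Both $s_{i-1}$ and $s_i$ are at most $\tau_i$, and $\sum|s_i-s_{i-1}|\le2\Delta$. By (5.2), the last sum is at most $C\epsilon\Delta$. The same argument applies with $\xi=b$ on the intervals $[s_i',t_1]$. Together they give
$$\sum_i\big(d_i(s_i)+d_i(s_i')\big)\le C_{\mathbb B}+C\epsilon\Delta. \tag{5.3}$$

On $(s_i,s_i')$, one of $X_i,X_{i+1}$ is early and the other is late. Apply (5.1) with $\xi=a$ on these intervals, and use (5.2) and (5.3):
$$(c|b-a|-C\epsilon)\,\Delta\le C\sum_i\big(d_i(s_i)+d_i(s_i')\big)+C_{\mathbb B}\le C_{\mathbb B}+C\epsilon\Delta .$$
If $\epsilon_0$ is small, then $\Delta\le C_{\mathbb B}/|b-a|$. Finally,
$$\sum_i|y_{i+1}-y_i|\le\sum_id_i(s_i)+(1+L)\Delta ,$$
which is bounded independently of $N$. ∎

## 6. Proof of Theorem B

We use three standard facts.

- **(F1)** If the divergence of a bounded planar field is a Radon measure, it vanishes on $\mathcal H^1$-null sets [CF2].
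- **(F2)** If $\mu\ge0$ is a Radon measure and $\mu(A)=0$, then $\mu(B_r(y))=o(r)$ for $\mathcal H^1$-a.e. $y\in A$ [AFP, Theorem 2.56].
- **(F3)** Let $\mu\ll\mathcal H^1$ be a signed Radon measure and $\Sigma$ a countable union of Lipschitz curves. Write $\mu\llcorner\Sigma=\vartheta\,\mathcal H^1\llcorner\Sigma$. At $\mathcal H^1$-a.e. $y\in\Sigma$, the rescalings $r^{-1}\mu(y+r\,\cdot)$ converge to $\vartheta(y)$ times length measure on the tangent line. This follows from (F2) and [AFP, Theorem 2.83].

The space $\mathcal E$ is separable. Applying the Radon–Nikodym theorem on a countable dense $\mathbb Q$-subspace, we obtain functionals $T_y\in\mathcal E^*$, measurable in $y$, with
$$\mu_P=T_y(P)\,\nu .$$
Since $\nu$ is minimal, $\|T_y\|=1$ for $\nu$-a.e. $y$. In particular $\nu\ll\mathcal H^1$, by (F1). For $\nu$-a.e. $y$, $T_y$ vanishes on constant pairs and on the pairs $(u_i,f_i)$.

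By exhaustion, choose a countable union $\Sigma$ of Lipschitz curves such that $\nu_*=\nu\llcorner(\Omega\setminus\Sigma)$ vanishes on every Lipschitz curve. We prove that $T_y=0$ for $\nu_*$-a.e. $y$, which forces $\nu_*=0$.

Lemmas 5.2 and 5.3 will be applied to fields $\zeta P^\pm_\rho(u)$, with $\rho\ge0$ and a cutoff $\zeta\ge0$ supported in $\mathbb B$. Their divergence equals $\mu_{P^\pm_\rho}$ on any open set where $\zeta=1$. Countably many such sets cover $\Omega$, so we omit the cutoff from the notation.

**Step 1: off $\Sigma$, the dissipation sits at a single level.** Choose $\epsilon_1<1/2$ with $\epsilon_1\max|\partial_\xi v_\xi|\le\epsilon_0$. Let $a<b$, and let $\rho,\tilde\rho\in C^1(I)$ be nonnegative and supported within distance $\epsilon_1(b-a)$ of $b$ and of $a$, respectively.

The fields $P^+_\rho(u)$ and $P^-_{\tilde\rho}(u)$ are disjoint. Their speeds are averages of $v_\xi(u)$ over the supports of $\rho$ and $\tilde\rho$. So Lemma 5.3 applies to them in either order. Together with Lemma 5.2, this shows that
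$$\min\big\{|\mu_{P^+_\rho}|,\,|\mu_{P^-_{\tilde\rho}}|\big\}$$
is rectifiable. Hence
$$T_y(P^+_\rho)\,T_y(P^-_{\tilde\rho})=0\qquad\text{for }\nu_*\text{-a.e. }y. \tag{6.1}$$
By separability, the exceptional set can be chosen independently of $(\rho,\tilde\rho)$.

Let $S^\pm_y\subset I$ be the support of the functional $\rho\mapsto T_y(P^\pm_\rho)$ on $C^1(I)$. Supports are detected by nonnegative test functions. So (6.1) excludes the existence of $a<b$ with $a\in S^-_y$ and $b\in S^+_y$. The Borel function $w_0(y)=\max(S^+_y\cup\{w_-\})$ therefore satisfies
$$S^+_y\subset[w_-,w_0],\qquad S^-_y\subset[w_0,w_+].$$

The pair $\int_{w_0}^w\rho V_\xi\,d\xi$ equals $P^+_\rho$ if $\rho$ is supported above $w_0$. It equals $-P^-_\rho$ if $\rho$ is supported below $w_0$. So applying $T_y$ to it defines a bounded functional on $C^1(I)$ supported at $w_0$. Thus, for $\nu_*$-a.e. $y$,
$$T_y\Big(\int_{w_0}^w\rho(\xi)V_\xi\,d\xi\Big)=\alpha(y)\,\rho(w_0)+\beta(y)\,\rho'(w_0). \tag{6.2}$$

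**Step 2: $\beta=0$.** For $k\in I$ consider the Kruzhkov-type pairs
$$Q^+_k=\mathbf 1_{\{w>k\}}\int_k^wV_\xi\,d\xi,\qquad Q^-_k=\mathbf 1_{\{w<k\}}\int_w^kV_\xi\,d\xi .$$
They are uniform limits of elements of $\mathcal E$, and $Q^+_k-Q^-_k\in\mathcal E$.

By the Riesz theorem, there are measures $\pi_y$ on $I$, of total variation at most $C$, such that
$$T_y(P^+_\rho)=\int_I\rho'\,d\pi_y\qquad\text{whenever }\rho\in C^1(I),\ \rho(w_-)=0 .$$
For such $\rho$ we have $P^+_\rho=\int_I\rho'(k)\,Q^+_k\,dk$. Hence the Radon measure $\pi=\nu(dy)\otimes\pi_y(dk)$ satisfies
$$\int\phi(y)\psi(k)\,d\pi=-\int_I\psi(k)\int\nabla\phi\cdot Q^+_k(u)\,dy\,dk$$
for $\phi\in C^1_c(\Omega)$ and $\psi\in C(I)$. The identity extends to bounded Borel $\psi$.

It follows that $|\pi|(\Omega\times N)=0$ for every Lebesgue null set $N\subset I$. We may therefore disintegrate $\pi=m_k(dy)\otimes dk$. For a.e. $k$, the Radon measure $m_k$ equals $\operatorname{div}Q^+_k(u)$.

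We have $P^+_\rho=\int_{w_0}^w\rho V_\xi\,d\xi+\int_{w_-}^{w_0}\rho V_\xi\,d\xi$. So (6.2) shows that, for $\nu_*$-a.e. $y$, the measure $\pi_y$ is $\beta(y)\delta_{w_0(y)}$ plus an absolutely continuous measure. Put $A_k=\{y\notin\Sigma:w_0(y)=k\}$. Computing the $|\pi|$-measure of the graph of $w_0$ over $\Omega\setminus\Sigma$ in two ways gives
$$\int|\beta|\,d\nu_*=\int_I|m_k|(A_k)\,dk. \tag{6.3}$$

The sets $A_k$ are disjoint, so $\nu(A_k)=0$ for all but countably many $k$. Fix such a $k$ for which $m_k=\operatorname{div}Q^+_k(u)$. Since $Q^+_k-Q^-_k\in\mathcal E$, the divergence of $Q^-_k(u)$ is also a Radon measure, and it agrees with $m_k$ on $A_k$. The two fields are disjoint. By Lemma 5.2, $|m_k|\llcorner A_k$ is rectifiable.

On the other hand, (F2) gives $\nu(B_r(y))=o(r)$ for $\mathcal H^1$-a.e. $y\in A_k$. For $\phi\in C^1_c(B_1)$ and any $P\in\mathcal E$,
$$\frac1r\Big|\int\phi\Big(\frac{\cdot-y}r\Big)dm_k\Big|\le C_\phi\Big(\|Q^+_k-P\|_\infty+\|P\|_{C^2}\frac{\nu(B_r(y))}r\Big).$$
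Let $r\to0$ and then let $P\to Q^+_k$ uniformly. The rescalings of $m_k$ thus tend to zero at $\mathcal H^1$-a.e. point of $A_k$. By (F1) and (F3), $|m_k|(A_k)=0$. Now (6.3) gives $\beta=0$ for $\nu_*$-a.e. $y$.

**Step 3: $T_y=0$.** Repeat Steps 1 and 2 for $z$, with the corresponding family $\hat V_\xi$ and level $z_0(y)$. Fix $y$ for which all the conclusions hold, and let $u_*$ be the state with coordinates $(w_0,z_0)$.

Every $P=(\eta,q)\in\mathcal E$ can be written as
$$P=P(u_*)+\int_{w_0}^w\rho_1(\xi)V_\xi\,d\xi+\int_{z_0}^z\rho_2(\xi)\hat V_\xi\,d\xi,\qquad\rho_1,\rho_2\in C^1. \tag{6.4}$$
Indeed, define $\rho_1$ by the Volterra equation
$$\eta_w(w,z_0)=g(w,z_0)\rho_1(w)+\int_{w_0}^w\rho_1(\xi)\,\partial_w\Theta_\xi(w,z_0)\,d\xi,$$
and define $\rho_2$ symmetrically. The entropies on the two sides of (6.4) then agree on $\{z=z_0\}\cup\{w=w_0\}$. By uniqueness for the Goursat problem they agree everywhere. The fluxes agree because they have the same gradient and the same value at $u_*$.

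The numbers $\rho_1(w_0)$ and $\rho_2(z_0)$ are fixed multiples of $\eta_w(u_*)$ and $\eta_z(u_*)$. By (6.2) and Step 2, there is a vector $\mathbf c$, independent of $P$, such that
$$T_y(P)=\mathbf c\cdot D\eta(u_*).$$
Taking $P=(u_i,f_i)$ for $i=1,2$ gives $\mathbf c=0$.

Thus $\nu_*=0$, and $\nu=\vartheta\,\mathcal H^1\llcorner\Sigma$ for some density $\vartheta$. By (F2) and (F3), $J$ coincides with $\Sigma\cap\{\vartheta>0\}$ up to an $\mathcal H^1$-null set. This proves Theorem B. ∎

## 7. Proof of Corollary C

**(i)** Only here do we use the following two theorems of Talamini on finite entropy solutions.

- On a half-plane $\{t\ge t_0\}$, they are continuous in time with values in $L^1_{\rm loc}$ [T25, Theorem 1.1].
- At a.e. point of a Lipschitz graph $x=\gamma(t)$, they have one-sided limits in the sense of $L^1$ averages over half-balls [T26, Theorem 1.8].

By (F3) and Theorem A(i), at $\mathcal H^1$-a.e. $y\in J$ a subsequence of $u(y+r\,\cdot)$ converges in $L^1_{\rm loc}(\mathbb R^2)$ as $r\to0$. The limit $U$ is a finite entropy solution, and
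$$\operatorname{div}P(U)=\vartheta(y)\,T_y(P)\,\mathcal H^1\llcorner\ell_y\qquad\text{for all }P\in\mathcal E. \tag{7.1}$$
Here $\ell_y$ is the tangent line and $\vartheta(y)T_y\ne0$. The time continuity of $U$ excludes $\ell_y=\{t=0\}$.

Hence $J$ is covered, up to a null set, by countably many Lipschitz graphs $x=\gamma(t)$. So the traces $u^\pm$ exist a.e. on $J$, and $U=u^\pm$ on the two sides of $\ell_y$. Then (7.1) gives $\vartheta T_y(P)=(P(u^+)-P(u^-))\cdot n$. In particular $u^+\ne u^-$, and Theorem B gives the formula for $\mu_P$.

**(ii)** Take $r=1$. By Theorem B, $\nu=0$ in $B_2$. Let $a<b$ be rational numbers in the interior of $I$. The fields $V_b(u)\mathbf 1_{\{w>b\}}$ and $V_a(u)\mathbf 1_{\{w<a\}}$ are bounded pointwise limits of fields $P^\pm_\rho(u)$, so they are divergence-free in $B_2$.

Multiply them by a cutoff that is supported in $B_2$ and equals $1$ on $B_{3/2}$. This gives two disjoint flows. By (S3), almost every curve that lies in $B_1$ at a time $t$ is defined on $[t-c,t+c]$.

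By Lemma 5.1, almost every such pair $\gamma,\tilde\gamma$ is ordered. Apply (5.1) with $\xi=a$ between the two curves. The error term and the flux through $\tilde\gamma$ both vanish. The flux through $\gamma$ has a fixed sign and size at least $c(b-a)$. So $m^a$ is monotone, with $|(m^a)'|\ge c(b-a)$. Since $m^a\ge0$ throughout $[t-c,t+c]$, we get
$$|\gamma(t)-\tilde\gamma(t)|\ge c(b-a).$$

By (S1), for a.e. $(t,x,x')$ with both points in $B_1$, the inequalities $w(t,x')<a<b<w(t,x)$ therefore imply $|x-x'|\ge c(b-a)$. Hence $|\partial_xw|\le C$ in $B_1$. The same holds for $z$, and the equation bounds $\partial_tu$.

If $u$ is continuous, the rescalings of every $\mu_P$ tend to zero in distributions at every point. By Theorem B and (F3), $\nu=0$, so the estimate applies on every ball. ∎
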